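\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}

\title{A proof of the fractional illumination conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fractional illumination number of an $n$-dimensional convex body is at most $2^n$, with equality only for parallelotopes, as conjectured by Nasz\'odi and by Artstein-Avidan and Slomka. An $L^2$ identity gives the inequality and shows that an extremal body weakly tiles its double. We then classify the convex bodies that weakly tile one of their dilates. It follows that the usual illumination conjecture holds for $m$-fold illumination and for $s$-th Cartesian powers, once $m$ and $s$ exceed constants depending only on $n$.
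\end{abstract}

\maketitle

\section{Introduction}

In this paper, a convex body is a compact convex subset of $\bR^n$ with nonempty interior. A direction $u\in S^{n-1}$ \emph{illuminates} a boundary point $x$ of a convex body $K$ if $x+tu\in\Int K$ for some $t>0$. The \emph{illumination number} $I(K)$ is the least number of directions that together illuminate $\partial K$. The \emph{Illumination Conjecture} of Levi, Hadwiger and Boltyanski \cite{Lev55,Had57,Bol60} predicts that $I(K)\le 2^n$, with equality only for parallelotopes. See \cite{BK18} for a survey.

Its linear programming relaxation was introduced by Nasz\'odi \cite{Nas09}. The \emph{fractional illumination number} $I^*(K)$ is the infimum of the total masses of the Borel measures $\mu$ on $S^{n-1}$ such that
\[
\mu(\{u\mid u\text{ illuminates }x\})\ge 1\quad\text{for all }x\in\partial K.
\]
Nasz\'odi conjectured that $I^*(K)\le 2^n$. He proved this for centrally symmetric bodies, and obtained the bound $\binom{2n}{n}$ in general. Artstein-Avidan and Slomka \cite{AS15} formulated the conjecture, together with its equality case, in terms of the weighted covering numbers of \cite{AR11}, and established it for centrally symmetric bodies. Without symmetry, the bound $I(K)\le 4^ne^{-c\sqrt n}$ was proved in \cite{HSTV22}, and it improves to $4^ne^{-cn}$ by \cite{CHMT24,KL25}.

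\subsection{Main Theorems}

Our first result settles the fractional conjecture for all convex bodies.

\begin{thm}\label{t-main}
Every convex body $K\subseteq\bR^n$ satisfies $I^*(K)\le 2^n$. Equality holds if and only if $K$ is a parallelotope.
\end{thm}

We deduce it from a statement about coverings by homothetic copies of any ratio. Below, $N^*(S,T)$ is the fractional covering number of $S$ by translates of $T$ (Definition \ref{d-cover}). The case $\lambda=1$ is the weighted Levi--Hadwiger conjecture of \cite{AS15}, see Remark \ref{r-AS}.

\begin{thm}\label{t-lambda}
Let $K\subseteq\bR^n$ be a convex body and let $\lambda>0$. Then
\[
N^*(K,\lambda\Int K)\le\Big(1+\frac1\lambda\Big)^n.
\]
Equality holds if and only if $K$ is a parallelotope and $1/\lambda$ is an integer.
\end{thm}

The equality case leads to exact statements about finite sets of directions. Let $I_m(K)$ be the least number of directions, repetitions allowed, such that each point of $\partial K$ is illuminated by at least $m$ of them (cf.\ \cite{Sri}). The Illumination Conjecture is the case $m=1$ of the conclusion of the next theorem, and it would imply that conclusion for every $m$.

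\begin{thm}[Multiple illumination]\label{t-multiple}
For each $n$ there is an integer $m_0(n)$ with the following property. For every convex body $K\subseteq\bR^n$ and every $m\ge m_0(n)$, we have
\[
I_m(K)\le 2^nm,
\]
with equality if and only if $K$ is a parallelotope.
\end{thm}

The proof also shows that $2^n$ is an isolated value of $I^*$.

\begin{cor}\label{c-gap}
For each $n$ there is some $\epsilon_n>0$ such that $I^*(K)\le 2^n-\epsilon_n$ for every convex body $K\subseteq\bR^n$ other than a parallelotope.
\end{cor}

Our last result says that a counterexample to the Illumination Conjecture, if there is one, does not survive taking high Cartesian powers.

\begin{thm}\label{t-product}
For each $n$ there is an integer $s_0(n)$ with the following property. Let $K$ be a Cartesian product of convex bodies of dimension at most $n$, at least $s_0(n)$ of which are not parallelotopes. Then $I(K)<2^{\dim K}$.

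In particular, the Illumination Conjecture holds for $L^s$ whenever $L\subseteq\bR^n$ is a convex body and $s\ge s_0(n)$.
\end{thm}

\begin{rem}
We do not prove the Illumination Conjecture itself. The constants $m_0(n)$, $\epsilon_n$ and $s_0(n)$ come from a compactness argument and are not explicit. The Illumination Conjecture would allow $\epsilon_n=1$. For $n\ge2$ this would be optimal, as one sees by cutting a small corner off a cube.
\end{rem}

\subsection{Outline of the proof}

Giving the same weight to all translates of $T$ that meet $S$ yields the familiar bound $N^*(S,T)\le|S-T|/|T|$. For $S=K$ and $T=\Int K$, this is $2^n$ when $K$ is centrally symmetric, but it is $\binom{2n}{n}$ for a simplex. In Section \ref{ss-sum} we show that the difference $S-T$ can always be replaced by the sum $S+T$. By duality, $N^*(S,T)$ is the mass of a measure $\sigma$ on $S$ with $\sigma*\one_{-T}\le1$. The functions $\sigma*\one_{-T}$ and $\sigma*\one_T$ have the same $L^1$ and $L^2$ norms, and the second one vanishes outside $S+T$. The equality of the $L^2$ norms is the continuous form of the standard identity $E(A,B)=E(A,-B)$ for additive energy, see \cite[Section 2.3]{TV06}.

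When equality holds in Theorem \ref{t-lambda}, we obtain a positive measure $\sigma$ with $\sigma*\one_K=\one_{RK}$, where $R=1+1/\lambda$. In the terminology of Lev and Matolcsi \cite{LM22}, the body $K$ \emph{weakly tiles} $RK$. For genuine tilings, it is classical that $K$ must then be a parallelotope. This goes back to Groemer \cite{Gro61}, and it underlies the equality case of the Danzer--Gr\"unbaum theorem \cite{DG62}. Our measure, however, is not known to be discrete, and $K$ is not known to be symmetric.

We treat this situation in Section \ref{ss-rigid}. Each extreme point forces an atom of $\sigma$, so $K$ is a polytope. The volumes of the sections parallel to a facet then satisfy a one-dimensional refinement equation. As in the study of refinable splines \cite{LLS95}, the zero set of their Laplace transform is stable under multiplication by $R$. Combining this with an observation of P\'olya \cite{Pol18} on transforms of monotone functions, we find that all these sections have the same volume. This leaves room for only $n$ pairs of facets.

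For the applications in Section \ref{s-app}, we use that a strict inequality $N^*(K,\Int K)<2^n$ is witnessed by a finite multiple covering, which persists when $K$ is perturbed. Near a parallelotope we use the theorem of Livshyts and Tikhomirov \cite{LT20} instead. Compactness then gives bounds that are uniform in $K$.

\section{Preliminaries}

\noindent{\bf Notation and Conventions:} Our reference for standard facts on convex bodies is \cite{Sch14}. We write $|A|$ for the Lebesgue measure of $A\subseteq\bR^n$, and $\one_A$ for its indicator function. The $(n-1)$-dimensional volume is denoted by $|\cdot|_{n-1}$. All other measures are finite positive Borel measures, and
\[
(\sigma*f)(z)=\int f(z-x)\rd\sigma(x).
\]
Thus $(\sigma*\one_T)(z)=\sigma(z-T)$.

\subsection{Fractional coverings}

\begin{defn}\label{d-cover}
Let $S\subseteq\bR^n$ be a nonempty compact set and let $T\subseteq\bR^n$ be a nonempty bounded open set. The \emph{fractional covering number} $N^*(S,T)$ is the infimum of $\sum_i w_i$ over all finite families of points $y_i\in\bR^n$ and weights $w_i\ge0$ such that
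\[
\sum_i w_i\one_{y_i+T}\ge1\quad\text{on }S.
\]
A measure $\sigma$ on $S$ is called \emph{$T$-separated} if $\sigma(y+T)\le1$ for all $y\in\bR^n$.
\end{defn}

We need the following version of linear programming duality (cf.\ \cite{AR11,AS15}). We include the proof because it matters for us that the maximum is attained.

\begin{lem}\label{l-duality}
The number $N^*(S,T)$ is the maximum of $\sigma(S)$ over all $T$-separated measures $\sigma$ on $S$.
\end{lem}

\begin{proof}
Integrating a fractional covering against a $T$-separated measure $\sigma$ gives $\sigma(S)\le N^*(S,T)$.

For a continuous function $f\colon S\to\bR$, let $p(f)$ be the infimum of $\sum_i w_i$ over the finite families with $w_i\ge0$ and $\sum_i w_i\one_{y_i+T}\ge f$ on $S$. Since $S$ is compact, $p$ is finite. It is also nonnegative and sublinear, and $p(1)=N^*(S,T)$. By the Hahn--Banach theorem there is a linear functional $\Lambda\le p$ with $\Lambda(1)=p(1)$. If $f\le0$, then $\Lambda(f)\le p(f)=0$. Hence $\Lambda$ is positive, and it is given by a measure $\sigma$ on $S$ of mass $N^*(S,T)$.

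The set $S\cap(y+T)$ is open in $S$, so its measure is the supremum of $\Lambda(f)$ over the continuous functions with $0\le f\le\one_{y+T}$ on $S$. Each of these satisfies $\Lambda(f)\le p(f)\le1$. Thus $\sigma$ is $T$-separated.
\end{proof}

\begin{lem}\label{l-shrink}
Let $K$ be a convex body with $0\in\Int K$, and let $c>0$. Suppose that a finite sum $\sum_i w_i\one_{y_i+\Int K}$ with $w_i\ge0$ is at least $c$ on $K$. Then there is some $\rho\in(0,1)$ such that
\[
\sum_i w_i\one_{y_i+\rho\Int K}\ge c\quad\text{on }\rho^{-1}K.
\]
\end{lem}

\begin{proof}
Let $U_\rho$ be the set where $\sum_i w_i\one_{y_i+\rho\Int K}\ge c$. It is open, being a finite union of finite intersections of open sets. The sets $U_\rho$ increase with $\rho$, and their union over $\rho<1$ contains $K$. Hence $K\subseteq U_{\rho_0}$ for some $\rho_0<1$. For $\rho\in(\rho_0,1)$ close to $1$ we get $\rho^{-1}K\subseteq U_{\rho_0}\subseteq U_\rho$.
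\end{proof}

\begin{rem}\label{r-AS}
The conjecture in \cite{AS15} concerns the limit, as $\rho\to1^-$, of the weighted covering number of $K$ by translates of the closed body $\rho K$. By Lemma \ref{l-shrink} and the inclusion $\rho K\subseteq\Int K$, this limit equals $N^*(K,\Int K)$.
\end{rem}

\subsection{Multiple coverings and illumination}

Let $H_m(K)$ be the least number of translates of $\Int K$, repetitions allowed, that cover each point of $K$ at least $m$ times. This is an affine invariant of $K$, and it is nondecreasing and subadditive in $m$. A classical theorem of Boltyanski \cite{Bol60} (see also \cite{BK18}) states that
\begin{equation}\label{e-Boltyanski}
I(K)=H_1(K).
\end{equation}

\begin{lem}\label{l-basic}
Let $K\subseteq\bR^n$ be a convex body and let $m\ge1$.
\begin{enumerate}
\item We have $I^*(K)\le N^*(K,\Int K)\le H_m(K)/m$ and $I_m(K)\le H_m(K)$.
\item If $K$ is a parallelotope, then $I^*(K)=2^n$ and $I_m(K)=2^nm$.
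\item If $N^*(K,\Int K)<2^n$, then $H_q(K)\le2^nq-1$ for some $q\ge1$.
\item We have $H_m(K')\le H_m(K)$ for all convex bodies $K'$ sufficiently close to $K$ in the Hausdorff metric.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in\partial K$ lies in $y+\Int K$, then $y\ne0$ and the direction of $-y$ illuminates $x$. So every fractional or multiple covering gives a fractional or multiple illumination of at most the same size. An $m$-fold covering with all weights $1/m$ is a fractional covering. This proves (1).

For (2) we may take $K=[-1,1]^n$. No direction illuminates two vertices, while the directions of the $2^n$ vectors $(\pm1,\dots,\pm1)$ illuminate the whole boundary.

For (3), take a fractional covering of total weight less than $2^n$. Increase its weights slightly to make them rational, and multiply them by a common denominator $q$.

For (4), we may assume that $0\in\Int K$. Apply Lemma \ref{l-shrink} to an optimal $m$-fold covering $\{y_i+\Int K\}$. Then $\{y_i+\Int K'\}$ is an $m$-fold covering of $K'$ whenever $\rho K\subseteq K'\subseteq\rho^{-1}K$, and these bodies form a neighborhood of $K$.
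\end{proof}

The next result is due to Levi for $n=2$ and to Livshyts and Tikhomirov for $n\ge3$. It plays no role in the proofs of Theorems \ref{t-main} and \ref{t-lambda}.

\begin{thm}[\cite{Lev55,LT20}]\label{t-LT}
For each $n\ge2$ there is some $\delta>0$ with the following property. If a convex body $K\subseteq\bR^n$ is not a parallelotope and
\[
[-1,1]^n\subseteq K\subseteq(1+\delta)[-1,1]^n,
\]
then $I(K)\le2^n-1$.
\end{thm}

\section{Fractional coverings and weak tilings}

We first bound $N^*(S,T)$ for arbitrary $S$ and $T$, and identify the extremal measures as weak tilings. We then determine when a convex body weakly tiles a dilate of itself.

\subsection{Extremal measures are weak tilings}\label{ss-sum}

No convexity is needed in this subsection.

\begin{thm}\label{t-sum}
Let $S\subseteq\bR^n$ be a nonempty compact set and let $T\subseteq\bR^n$ be a nonempty bounded open set. Then
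\[
N^*(S,T)\le\frac{|S+T|}{|T|}.
\]
If equality holds, then there is a measure $\sigma$ on $S$ such that $\sigma*\one_T=\one_{S+T}$ almost everywhere.
\end{thm}

\begin{proof}
Let $N=N^*(S,T)$. By Lemma \ref{l-duality}, there is a $T$-separated measure $\sigma$ on $S$ of mass $N$. Set
\[
\varphi=\sigma*\one_T\quad\text{and}\quad\psi=\sigma*\one_{-T}.
\]
Then $\varphi$ vanishes outside $S+T$, while $\psi(y)=\sigma(y+T)\in[0,1]$ for all $y$. By Fubini's theorem, $\int\varphi=\int\psi=N|T|$ and
\begin{align*}
\int\varphi^2&=\iint|(x+T)\cap(x'+T)|\rd\sigma(x)\rd\sigma(x'),\\
\int\psi^2&=\iint|(x-T)\cap(x'-T)|\rd\sigma(x)\rd\sigma(x').
\end{align*}
The reflection $z\mapsto x+x'-z$ maps $(x+T)\cap(x'+T)$ onto $(x'-T)\cap(x-T)$. Therefore $\int\varphi^2=\int\psi^2$. Expanding the square, we obtain
\begin{equation}\label{e-deficit}
|S+T|-N|T|=\int_{S+T}(1-\varphi)^2+\int_{\bR^n}\psi(1-\psi).
\end{equation}
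Both terms on the right are nonnegative, which proves the inequality. In the case of equality the first term vanishes, so $\varphi=\one_{S+T}$ almost everywhere.
\end{proof}

\subsection{Only parallelotopes weakly tile their dilates}\label{ss-rigid}

The goal of this subsection is the following rigidity statement.

\begin{thm}\label{t-rigid}
Let $K\subseteq\bR^n$ be a convex body and let $R>1$. Suppose that there is a measure $\sigma$ on $(R-1)K$ such that
\begin{equation}\label{e-tiling}
\sigma*\one_K=\one_{RK}\quad\text{almost everywhere}.
\end{equation}
Then $K$ is a parallelotope and $R$ is an integer.
\end{thm}

We start by locating some atoms of $\sigma$.

\begin{lem}\label{l-polytope}
Under the assumptions of Theorem \ref{t-rigid}, the body $K$ is a polytope.
\end{lem}

\begin{proof}
Let $v$ be an extreme point of $K$. By \eqref{e-tiling}, there are points $z_k\to Rv$ such that the sets
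\[
A_k=(R-1)K\cap(z_k-K)
\]
satisfy $\sigma(A_k)=1$. Let $(R-1)x$ be a limit point of a sequence whose $k$-th term lies in $A_k$. Then $x\in K$, and $Rv=(R-1)x+x'$ for some $x'\in K$. Since $v$ is extreme, we have $x=v$.

By compactness, every neighborhood of $(R-1)v$ therefore contains $A_k$ for all large $k$. It follows that $\sigma(\{(R-1)v\})\ge1$. As $\sigma$ is finite, $K$ has only finitely many extreme points.
\end{proof}

The next lemma will be applied to the volumes of the sections of $K$ parallel to a facet.

\begin{lem}\label{l-refinement}
Let $a\colon[0,w]\to\bR_{\ge0}$ be a continuous, log-concave and piecewise polynomial function that is positive on $[0,w)$, and extend it by zero to $\bR$. Let $R>1$ and $M>0$. Suppose that there is a compactly supported measure $\tau$ on $[0,\infty)$ such that
\begin{equation}\label{e-refinement}
(\tau*a)(t)=M\,a(t/R)\quad\text{for almost all }t\in\bR.
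\end{equation}
Then $a$ is constant on $[0,w]$ and $R$ is an integer.
\end{lem}

\begin{proof}
We first show that $a$ is nonincreasing on $[0,w]$. For almost all $t\in(0,w)$ we have
\[
\int_{[0,t]}a(t-s)\rd\tau(s)=M\,a(t/R).
\]
Letting $t\to0$ through such values and using $a(0)>0$, we get $\tau(\{0\})=M$. Keeping only the contribution of this atom gives $a(t)\le a(t/R)$ for almost all $t\in[0,w]$, hence for all of them by continuity. By iteration, $a(t)\le a(0)$. A log-concave function on $[0,w]$ that attains its maximum at $0$ is nonincreasing, as claimed.

Next consider the entire functions
\[
A(\zeta)=\int_0^w a(t)e^{-\zeta t}\rd t\quad\text{and}\quad B(\zeta)=\int e^{-\zeta t}\rd\tau(t).
\]
Equation \eqref{e-refinement} gives $B(\zeta)A(\zeta)=MR\,A(R\zeta)$. Thus
\begin{equation}\label{e-zeros}
A(\zeta)=0\quad\Longrightarrow\quad A(R^k\zeta)=0\text{ for all integers }k\ge0.
\end{equation}
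The function $A$ has at least one zero. Indeed, it is of exponential type, so otherwise $A(\zeta)=e^{\alpha\zeta+\beta}$ by Hadamard's factorization theorem. Then $A(i\theta)A(-i\theta)$ would be a nonzero constant, contrary to the Riemann--Lebesgue lemma. Fix a zero $\zeta_0$, and note that $\zeta_0\ne0$ since $A(0)>0$.

We claim that $\operatorname{Re}\zeta_0=0$. If $\operatorname{Re}\zeta_0>0$, then by dominated convergence
\[
\rho A(\rho\zeta_0)=\int_0^{\rho w}a(s/\rho)e^{-\zeta_0s}\rd s\longrightarrow\frac{a(0)}{\zeta_0}\ne0\qquad(\rho\to+\infty),
\]
which contradicts \eqref{e-zeros}. Suppose now that $\operatorname{Re}\zeta_0<0$. For small $s>0$, the function $a(w-s)$ is a positive polynomial in $s$. So $a(w-s)=cs^j+O(s^{j+1})$ for some $c>0$ and some integer $j\ge0$, and $a(w-s)/s^j$ is bounded on $(0,w]$. Dominated convergence gives
\[
\rho^{j+1}e^{\rho\zeta_0w}A(\rho\zeta_0)=\int_0^{\rho w}\rho^j a(w-s/\rho)e^{\zeta_0s}\rd s\longrightarrow\frac{c\,j!}{(-\zeta_0)^{j+1}}\ne0.
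\]
This again contradicts \eqref{e-zeros}, and the claim follows.

Write $\zeta_0=i\theta$ with $\theta\in\bR\setminus\{0\}$. Taking the imaginary part of $A(i\theta)=0$ and integrating by parts, we find
\begin{align*}
0&=\theta\int_0^w a(t)\sin(\theta t)\rd t\\
&=a(w)\big(1-\cos(\theta w)\big)+\int_0^w\big(-a'(t)\big)\big(1-\cos(\theta t)\big)\rd t.
\end{align*}
Both terms in the last line are nonnegative, and $1-\cos(\theta t)>0$ almost everywhere. Hence $a'=0$ almost everywhere on $[0,w]$, so $a$ is constant there.

Finally, the zero set of $A$ is now $\frac{2\pi i}{w}(\bZ\setminus\{0\})$. By \eqref{e-zeros} it is stable under multiplication by $R$, which forces $R\in\bZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-rigid}]
If $n=1$, we translate $K$ to an interval $[0,w]$ and apply Lemma \ref{l-refinement} to $a=\one_K$. Here and below, translating $K$ by a vector $b$ and $\sigma$ by $(R-1)b$ preserves the assumptions. From now on let $n\ge2$.

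By Lemma \ref{l-polytope}, $K$ is a polytope. Let $F$ be a facet with inner unit normal $e$, and let $w_F$ be the width of $K$ in the direction $e$. After a translation we may assume that $0\in F$. Set
\[
a(t)=\big|\{x\in K\mid\langle x,e\rangle=t\}\big|_{n-1}.
\]
On $[0,w_F]$ this function is continuous and piecewise polynomial, and it is log-concave by the Brunn--Minkowski inequality. It is positive on $[0,w_F)$ because $F$ is a facet.

Let $\tau$ be the image of $\sigma$ under $x\mapsto\langle x,e\rangle$. It is supported on $[0,(R-1)w_F]$. Integrating \eqref{e-tiling} over the hyperplanes orthogonal to $e$, we get
\[
(\tau*a)(t)=R^{n-1}a(t/R)\quad\text{for almost all }t.
\]
By Lemma \ref{l-refinement}, $R$ is an integer and $a$ is constant on $[0,w_F]$. In particular, the face of $K$ opposite to $F$ is a facet $F'$, and
\begin{equation}\label{e-facet}
|F'|_{n-1}=|F|_{n-1},\qquad w_F\,|F|_{n-1}=|K|.
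\end{equation}

Since $F$ was arbitrary, the facets of $K$ come in opposite pairs satisfying \eqref{e-facet}. Decompose $K$ into the pyramids over its facets with a common apex in $\Int K$. The heights of the two pyramids over $F$ and $F'$ add up to $w_F$, so their total volume is $\frac1n w_F|F|_{n-1}=\frac1n|K|$. There are therefore exactly $n$ pairs of facets. A convex body that is an intersection of $n$ slabs is a parallelotope.
\end{proof}

\section{Applications}\label{s-app}

We now deduce the statements of the introduction from Theorems \ref{t-sum} and \ref{t-rigid}.

\begin{proof}[Proof of Theorem \ref{t-lambda}]
Let $R=1+1/\lambda$. Rescaling by $1/\lambda$ gives
\[
N^*(K,\lambda\Int K)=N^*\big((R-1)K,\Int K\big).
\]
By convexity, $(R-1)K+\Int K=R\Int K$. So Theorem \ref{t-sum} bounds this number by $R^n$. If equality holds, then the same theorem provides a measure on $(R-1)K$ satisfying \eqref{e-tiling}, since $|\partial K|=0$. By Theorem \ref{t-rigid}, $K$ is a parallelotope and $1/\lambda=R-1$ is an integer.

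Conversely, let $K=[0,1]^n$ and $\lambda=1/k$ for a positive integer $k$. A translate of $\lambda\Int K$ contains at most one point of the grid $\{0,\frac1k,\dots,1\}^n$. The counting measure on this grid is thus $(\lambda\Int K)$-separated, and Lemma \ref{l-duality} gives $N^*(K,\lambda\Int K)\ge(k+1)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
If $K$ is not a parallelotope, then Lemma \ref{l-basic}(1) and Theorem \ref{t-lambda} with $\lambda=1$ give
\[
I^*(K)\le N^*(K,\Int K)<2^n.
\]
For parallelotopes we apply Lemma \ref{l-basic}(2).
\end{proof}

The remaining results are trivial for $n=1$. For $n\ge2$ they rest on a uniform version of the strict inequality above.

\begin{prop}\label{p-uniform}
For each $n\ge2$ there is a positive integer $q=q(n)$ such that
\begin{equation}\label{e-uniform}
H_q(K)\le2^nq-1
\end{equation}
for every convex body $K\subseteq\bR^n$ other than a parallelotope. Every positive multiple of $q$ has the same property.
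\end{prop}

\begin{proof}
If \eqref{e-uniform} holds for a given $K$ and $q$, then by subadditivity it holds for $K$ and all positive multiples of $q$. This proves the last assertion.

Let $B$ be the Euclidean unit ball, and let $\cK$ be the set of convex bodies $K$ with $B\subseteq K\subseteq nB$. By Blaschke's selection theorem, $\cK$ is compact in the Hausdorff metric. By John's theorem, it contains an affine image of every convex body.

We claim that for each $K_0\in\cK$ there are a neighborhood of $K_0$ and an integer $q$ such that \eqref{e-uniform} holds for all bodies in this neighborhood that are not parallelotopes. If $K_0$ is not a parallelotope, then $N^*(K_0,\Int K_0)<2^n$ by Theorem \ref{t-lambda}, and the claim follows from Lemma \ref{l-basic}(3) and (4). If $K_0$ is a parallelotope, then every body close to $K_0$ has an affine image lying between $[-1,1]^n$ and $(1+\delta)[-1,1]^n$. So the claim holds with $q=1$ by Theorem \ref{t-LT} and \eqref{e-Boltyanski}.

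Finitely many of these neighborhoods cover $\cK$. We take for $q(n)$ the product of the corresponding integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-multiple}]
By Lemma \ref{l-basic}(2), we may assume that $K$ is not a parallelotope. Let $q=q(n)$ and set $m_0(n)=2^nq^2$. For $m\ge m_0(n)$, monotonicity and subadditivity give
\begin{align*}
I_m(K)\le H_m(K)&\le\Big(\frac mq+1\Big)(2^nq-1)\\
&=2^nm-\frac mq+2^nq-1<2^nm.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-gap}]
By Lemma \ref{l-basic}(1) and Proposition \ref{p-uniform}, we can take $\epsilon_n=1/q(n)$.
\end{proof}

To pass from multiple coverings of the factors to a covering of their product, we use the standard random rounding argument, as in \cite{MP71}.

\begin{proof}[Proof of Theorem \ref{t-product}]
Write $K=P\times L$, where $P$ is a parallelotope or a point, and $L=K_1\times\dots\times K_s$ is the product of the factors that are not parallelotopes. Let $n_j=\dim K_j$, so that $2\le n_j\le n$, and let $d=\sum_j n_j$. Products of coverings are coverings, hence $H_1(K)\le2^{\dim P}H_1(L)$. By \eqref{e-Boltyanski}, it suffices to show that $H_1(L)<2^d$ when $s$ is large in terms of $n$.

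Set $q=q(2)\cdots q(n)$, $c=2^nq$ and $\theta=1-1/c$. By Proposition \ref{p-uniform}, each $K_j$ has a $q$-fold covering by translates $U_{j,1},\dots,U_{j,h_j}$ of $\Int K_j$, where
\[
h_j\le2^{n_j}q-1\le2^{n_j}q\,\theta\le c.
\]
To a point $x=(x_1,\dots,x_s)\in L$ we attach the set
\[
E(x)=\prod_{j=1}^s\{i\mid x_j\in U_{j,i}\}\subseteq\Omega:=\prod_{j=1}^s\{1,\dots,h_j\}.
\]
It has density at least $p:=2^{-d}\theta^{-s}$ in $\Omega$. As $x$ varies, at most $2^{cs}$ different sets $E(x)$ occur.

Choose $\lceil cs/p\rceil$ elements of $\Omega$ independently and uniformly at random. The probability that they miss one of the sets $E(x)$ is at most $2^{cs}e^{-cs}<1$. So some choice meets every $E(x)$. For such a choice, the corresponding translates $U_{1,i_1}\times\dots\times U_{s,i_s}$ of $\Int L$ cover $L$. Therefore
\[
H_1(L)\le2^d\,cs\,\theta^s+1.
\]
Since $c$ and $\theta<1$ depend only on $n$, there is an integer $s_0(n)\ge1$ such that $cs\,\theta^s\le\frac12$ for all $s\ge s_0(n)$. As $d\ge2$, we then have $H_1(L)\le2^{d-1}+1<2^d$.
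\end{proof}

\end{document}
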